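\documentclass[conference]{IEEEtran}

\usepackage{cite}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}
\title{Beating the Hurwitz--Radon Bound in\\ Real Sum-of-Squares Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\begin{abstract}
A sum-of-squares formula writes the product of two sums of $n$ squares as a sum of squares of bilinear forms. Hurwitz's problem asks how many squares are needed. Over the real numbers the best known bound has been $O(n^2/\log n)$, which comes from the Hurwitz--Radon identities of the 1920s.
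In this paper we show that this bound is not optimal, even up to powers of $\log n$. For every $n$ we construct a formula with rational coefficients and at most $32n^2\,2^{-(8\log_2 n)^{1/4}}$ squares.
Over the complex numbers we construct a formula with $O(n^{1.587})$ squares, which improves the bound $O(n^{1.62})$ of Hrube\v{s}.
\end{abstract}

\section{Introduction}\label{sec1}
The two-, four- and eight-square identities are the first cases of a formula
\begin{equation}\label{EqFormula}
(v_1^2+\cdots+v_a^2)(w_1^2+\cdots+w_b^2)=f_1^2+\cdots+f_c^2,
\end{equation}
where each $f_i$ is a bilinear form in $v$ and $w$. Hurwitz \cite{hurwitz1898} proved in 1898 that $a=b=c$ is possible only for the values $1,2,4,8$, and he asked which triples occur in general. The book of Shapiro \cite{shapiro} gives the history of this problem. Let $S_F(n)$ be the least $c$ for which (\ref{EqFormula}) has a solution with $a=b=n$ and coefficients in $F$. Expanding the product gives $S_F(n)\le n^2$.

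Radon \cite{radon} and Hurwitz \cite{hurwitz1923} settled the case $b=c$. Their identities have $a=2\log_2 b+O(1)$ when $b$ is a power of two, and adding up copies of them gives
\begin{equation}\label{EqHR}
S_{\R}(n)\le S_{\Z}(n)=O(n^2/\log n).
\end{equation}

Interest in the growth of $S_F(n)$ was renewed by Hrube\v{s}, Wigderson and Yehudayoff \cite{hwy2011}. They showed that a bound $S_{\C}(n)=\Omega(n^{1+\epsilon})$ would imply an exponential lower bound for noncommutative circuits computing the permanent. Later, Hrube\v{s} \cite{hrubes} proved that $S_{\C}(n)=O(n^{1.62})$. His construction needs $-1$ to be a sum of squares, so it does not apply over $\R$.

In this paper we focus on the real case, in which (\ref{EqFormula}) is a norm-preserving bilinear map of Euclidean spaces. To our knowledge it has remained open whether (\ref{EqHR}) gives the true order of $S_{\R}(n)$. Table~\ref{TableBounds} lists the best previous bounds known to us, together with the new ones.

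\renewcommand\arraystretch{1.5}
\begin{table}[htb]
\centering
\scriptsize
\begin{tabular}{|c|c|c|}
\hline
 & coefficients & number of squares \\ \hline
\cite{radon,hurwitz1923}: Hurwitz--Radon & $\Z,\Q,\R,\C$ & $O(n^2/\log n)$ \\ \hline
\cite{hrubes}: Hrube\v{s} & $\C$ & $O(n^{1.62})$ \\ \hline
Theorem \ref{ThReal} & $\Q,\R,\C$ & $O\big(n^2\,2^{-(8\log_2 n)^{1/4}}\big)$ \\ \hline
Theorem \ref{ThComplex} & $\C$ & $O(n^{1.587})$ \\ \hline
\end{tabular}
\caption{Upper bounds on $S_F(n)$.}
\label{TableBounds}
\end{table}

\subsection{Our Contribution}
Our approach has a parallel in coding theory. Wang and Zhang \cite{wangzhang} take the inclusion matrix of $(t-1)$-subsets versus $t$-subsets as a parity check matrix. Two of its columns overlap only in one prescribed position, yet its rank is small because the checks are highly redundant. We show that such a matrix gives a sum-of-squares formula, provided that overlapping columns can be labelled by anticommuting matrices. The forms $f_i$ are the coordinates of a syndrome, and their number is proportional to the rank. We obtain two results.
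\begin{itemize}
\item[(1)] We prove $S_{\Q}(n)\le 32n^2\,2^{-(8\log_2 n)^{1/4}}$. Hence $S_{\R}(n)=o(n^2/\log^C n)$ for every constant $C$, and the question above has a negative answer. The redundant checks come from a cuspidal character of a binary symplectic group. The one deep ingredient is a theorem of Lusztig, quoted as Theorem~\ref{ThLusztig}.
\item[(2)] We prove $S_{\C}(n)=O(n^{1.587})$, and the same bound over every field of odd characteristic. The proof is elementary. It uses inclusion matrices of subsets and refines the construction of \cite{hrubes}.
\end{itemize}
We do not determine the order of $S_{\R}(n)$. In particular, we do not obtain a bound $O(n^{2-\epsilon})$ over $\R$.

\subsection{Organization}
Section II reduces the problem to finding a parity check matrix of small rank. Section III constructs this matrix over $\Q$. Section IV treats complex coefficients. Section V compares the results with earlier work, and Section VI lists what remains open.

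\section{Formulas and Packings}\label{sec2}
We call (\ref{EqFormula}) an $[a,b,c]$ \emph{formula}. Setting variables to zero shows that $S_F(n)$ is nondecreasing. If an $[a,b,c]$ formula exists over $F$ and $n\ge\max\{a,b\}$, then splitting the two lists of $n$ variables into groups of size at most $a$ and $b$ gives
\begin{equation}\label{EqTile}
S_F(n)\le\Big\lceil\frac na\Big\rceil\Big\lceil\frac nb\Big\rceil c\le 4n^2\cdot\frac{c}{ab}.
\end{equation}

Let $\Omega=\mathbb{F}_2^m\times\mathbb{F}_2^m$ and $X=\Omega\setminus\{0\}$. For $x=(\alpha,\beta)$ and $y=(\alpha',\beta')$, the symplectic form is $[x,y]=\alpha\cdot\beta'+\alpha'\cdot\beta$. We put $N=2^{m+1}$ and write $\langle\cdot,\cdot\rangle$ for inner products. The next lemma gives a real version of the Pauli matrices.

\begin{lemma}\label{LePauli}
There are symmetric $N\times N$ signed permutation matrices $U_x$, $x\in\Omega$, such that $U_xU_y=(-1)^{[x,y]}U_yU_x$.
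\end{lemma}
\begin{proof}
Take unit vectors $e_z$ indexed by $z\in\mathbb{F}_2^m$. For $x=(\alpha,\beta)$ define $D_xe_z=(-1)^{\beta\cdot z}e_{z+\alpha}$. Then $D_xD_y=(-1)^{[x,y]}D_yD_x$ and $D_x^{\top}=D_x^{-1}=(-1)^{\alpha\cdot\beta}D_x$. Let $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Put $U_x=D_x\otimes I_2$ if $\alpha\cdot\beta=0$, and $U_x=D_x\otimes J$ otherwise. The second factor makes $U_x$ symmetric and does not change the commutation signs.
\end{proof}

\begin{definition}\label{DefPacking}
A \emph{packing} consists of a nonzero finite-dimensional vector space $A$ over $\Q$ with a positive definite inner product, and subspaces $E_x\subseteq A$ for $x\in X$, such that
\begin{equation}\label{EqOrth}
E_x\perp E_y\quad\mbox{whenever $x\ne y$ and $[x,y]=0$.}
\end{equation}
Its \emph{gain} is $R=\sum_{x\in X}\dim E_x/\dim A$.
\end{definition}

This is a rational projective packing, in the sense of \cite{roberson}, of the graph of pairs with $[x,y]=0$. We regard the map
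$$H:\bigoplus_{x\in X}E_x\to A,\qquad (v_x)\mapsto\sum_x v_x$$
as a parity check matrix. Its kernel is a code of rate at least $1-1/R$. The following lemma adapts the use of orthogonal vectors and anticommuting matrices in \cite{hrubes} to positive definite forms, with subspaces in place of single vectors.

\begin{lemma}\label{LeSyndrome}
A packing with gain $R$ and $\dim A=d$ gives a $[4Rd,\,N,\,4dN]$ formula over $\Q$.
\end{lemma}
\begin{proof}
First we arrange for rational orthonormal bases. A positive definite rational space $E$ has an orthogonal basis. If a basis vector has squared length $\lambda$, write $1/\lambda$ as a sum of four rational squares. Multiplication by the corresponding quaternion is a rational matrix $M$ with $M^{\top}M=\lambda^{-1}I_4$. Hence the orthogonal sum $E^4$ has an orthonormal basis over $\Q$. We replace $A$ and each $E_x$ by four copies, which preserves (\ref{EqOrth}).

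Let $V$ be the external orthogonal sum of the spaces $E_x$, so that $\dim V=4Rd$. For $v=(v_x)\in V$ and $w\in\Q^N$, take the syndrome
$$f(v,w)=\sum_{x\in X}v_x\otimes U_xw\ \in\ A\otimes\Q^N.$$
This is a bilinear map into a space of dimension $4dN$, and
$$\|f(v,w)\|^2=\sum_{x,y\in X}\langle v_x,v_y\rangle\; w^{\top}U_xU_yw .$$
Consider a term with $x\neq y$. If $[x,y]=0$, its first factor is zero by (\ref{EqOrth}). If $[x,y]=1$, then $(U_xU_y)^{\top}=U_yU_x=-U_xU_y$, so its second factor is zero. Since $U_x^2=I$, the terms with $x=y$ add up to $\|v\|^2\|w\|^2$. In orthonormal bases this is the required formula.
\end{proof}

We illustrate the lemma with the matrix of \cite{wangzhang}. The $2m\times2m$ matrix with zero diagonal and ones elsewhere is alternating and is its own inverse over $\mathbb{F}_2$. So $\Omega$ has a basis $\xi_1,\dots,\xi_{2m}$ with $[\xi_i,\xi_j]=1$ for all $i\ne j$. For $S\subseteq\{1,\dots,2m\}$ put $x_S=\sum_{i\in S}\xi_i$. If $|S|=|T|=t$, then
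\begin{equation}\label{EqSubsets}
[x_S,x_T]\equiv t^2-|S\cap T|\equiv t-|S\cap T|\pmod 2 .
\end{equation}
Now give the inclusion matrix of $(t-1)$-subsets versus $t$-subsets the signs of the simplicial boundary map. Its rank over $\Q$ is $\binom{2m-1}{t-1}$, the same as its binary rank in \cite{wangzhang}. Distinct columns $S,T$ are orthogonal unless $|S\cap T|=t-1$, and in that case $[x_S,x_T]=1$. Let $A$ be the column space, let column $S$ span $E_{x_S}$, and let all other $E_x$ be zero. This is a packing of gain $2m/t$. For $t=1$ it recovers (\ref{EqHR}). To do better we need a gain far larger than $m$.

\section{Construction over the Rationals}\label{sec3}
Let $G=\Sp_{2m}(2)$ be the isometry group of $\Omega$. It is transitive on $X$, and
\begin{equation}\label{EqOrder}
|G|=2^{m^2}\prod_{i=1}^m(4^i-1)<2^{2m^2+m}.
\end{equation}
For $x\in X$, let $P_x$ be the stabilizer of $x$. Let $K_x$ be the subgroup of $P_x$ that acts trivially on $x^{\perp}/\{0,x\}$. Then $P_x$ is a parabolic subgroup, $K_x$ is its unipotent radical, and $P_x/K_x\cong\Sp_{2m-2}(2)$.

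An irreducible complex character of a finite symplectic group is \emph{cuspidal} if, in the representation affording it, no nonzero vector is fixed by the unipotent radical of a proper parabolic subgroup. It is \emph{unipotent} if it occurs in some Deligne--Lusztig character $R_T(1)$. We use the following case of Lusztig's classification \cite[Theorem 8.2]{lusztig1977}; see also \cite[Table II]{lusztig1978} and \cite[Sections 13.7 and 13.8]{carter}.

\begin{theorem}[Lusztig]\label{ThLusztig}
Let $s\ge1$ and $m=s^2+s+1$.
\begin{itemize}
\item[(1)] The group $\Sp_{2m-2}(2)$ has exactly one cuspidal unipotent character $\sigma$.
\item[(2)] Regard $\sigma$ as a character of $P_x$ that is trivial on $K_x$. Then $\mathrm{Ind}_{P_x}^G\sigma=\pi+\pi'$, where $\pi$ and $\pi'$ are irreducible and $\pi'(1)=2^{2s+1}\pi(1)$.
\end{itemize}
\end{theorem}

Since $P_x$ has index $|X|$, part (2) gives
\begin{equation}\label{EqDegrees}
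|X|\,\sigma(1)=(2^{2s+1}+1)\,\pi(1).
\end{equation}
This can be checked against the degree formula in \cite[Section 13.8]{carter}. The symbols of $\sigma$ and $\pi$ each have one empty row, and their other rows are $(0,1,\dots,2s)$ and $(0,1,\dots,2s-1,2s+1)$.

Both characters are rational valued. Indeed, Galois conjugation preserves cuspidality, and it preserves unipotence because each $R_T(1)$ is integer valued. So it fixes $\sigma$ by part (1). It then permutes $\pi$ and $\pi'$, and it fixes both because their degrees differ.

We now define the packing, with $m=s^2+s+1$. Give the group algebra $\Q[G]$ the inner product in which the group elements are orthonormal. Left multiplication by $G$ preserves it. Fix $x_0\in X$, write $P=P_{x_0}$, and consider the rational idempotents
$$e_\pi=\frac{\pi(1)}{|G|}\sum_{g\in G}\pi(g^{-1})g,\qquad
e_\sigma=\frac{\sigma(1)}{|P|}\sum_{g\in P}\sigma(g^{-1})g .$$
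Put
\begin{equation}\label{EqDef}
A=e_\pi\Q[G],\qquad E_{x_0}=e_\sigma A,\qquad E_{gx_0}=gE_{x_0}.
\end{equation}
The space $E_{x_0}$ is the $\sigma$-isotypic part of $A$ as a $P$-module. It is stable under $P$, so $E_x$ is well defined for every $x\in X$. The group $K_{x_0}$ fixes $E_{x_0}$ pointwise, and hence $K_x$ fixes $E_x$ pointwise for every $x$.

The smallest case is a familiar one. For $s=1$ we have $\Sp_4(2)\cong S_6$, the character $\sigma$ is the sign, and the induced character has degree $63=7+56$. Up to multiplicity, the spaces $E_x$ are the $63$ root lines of the root system of type $\mathsf{E}_7$ in dimension $7$. The gain is $9$.

The next two lemmas give the orthogonality and the gain in general.

\begin{lemma}\label{LeChecks}
Let $x,y\in X$ be distinct with $[x,y]=0$. Then
\begin{equation}\label{EqCheck}
\sum_{g\in K_y}gv=0\quad\mbox{for all } v\in E_x .
\end{equation}
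Consequently, $E_x\perp E_y$.
\end{lemma}
\begin{proof}
By transitivity we may assume $x=x_0$. The vectors $x$ and $y$ are linearly independent, so there is an $x'$ with $[x,x']=1$ and $[y,x']=0$. Let $\Omega'$ be the orthogonal complement of the plane spanned by $x$ and $x'$. It is a symplectic space of dimension $2m-2$, and it contains $y$. Extend each element of $\Sp(\Omega')$ to $\Omega$ by fixing $x$ and $x'$. Then $\Sp(\Omega')$ is a subgroup of $P_x$ that maps isomorphically onto $P_x/K_x$. It acts on $E_x$ with character a multiple of $\sigma$.

Let $K'$ be the unipotent radical of the stabilizer of $y$ in $\Sp(\Omega')$. For $v\in E_x$, the vector $\sum_{g\in K'}gv$ lies in $E_x$ and is fixed by $K'$. Since $\sigma$ is cuspidal, this vector is zero.

Each element of $K'$ fixes $x$, $x'$ and $y$, and acts trivially on $(y^{\perp}\cap\Omega')/\{0,y\}$. The space $y^{\perp}$ is spanned by $x$, $x'$ and $y^{\perp}\cap\Omega'$. Hence $K'\subseteq K_y$, and summing over the left cosets of $K'$ in $K_y$ proves (\ref{EqCheck}).

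Finally, any $u\in E_y$ is fixed by $K_y$. Therefore
$$|K_y|\,\langle v,u\rangle=\sum_{g\in K_y}\langle gv,gu\rangle=\Big\langle\sum_{g\in K_y}gv,\;u\Big\rangle=0 ,$$
which proves the orthogonality.
\end{proof}

\begin{lemma}\label{LeGain}
The spaces in (\ref{EqDef}) form a packing with $\dim A\le|G|$ and gain $R=2^{2s+1}+1$.
\end{lemma}
\begin{proof}
Condition (\ref{EqOrth}) holds by Lemma~\ref{LeChecks}. The $G$-module $A$ has character $\pi(1)\pi$, so $\dim A=\pi(1)^2\le|G|$. By Frobenius reciprocity and Theorem~\ref{ThLusztig}, the character $\sigma$ occurs exactly once in the restriction of $\pi$ to $P$. Thus $\dim E_x=\sigma(1)\pi(1)$ for every $x$. The gain is $|X|\sigma(1)/\pi(1)$, which equals $2^{2s+1}+1$ by (\ref{EqDegrees}).
\end{proof}

\begin{theorem}\label{ThReal}
For every positive integer $n$,
$$S_{\R}(n)\le S_{\Q}(n)\le 32\,n^2\,2^{-(8\log_2 n)^{1/4}} .$$
\end{theorem}
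\begin{proof}
Write $\ell=\log_2 n$. If $\ell<32$, the right side exceeds $n^2$ and there is nothing to prove. Otherwise put
$$s=\big\lfloor(\ell/2)^{1/4}\big\rfloor-1\ge1,\qquad m=s^2+s+1 .$$
Lemmas~\ref{LeSyndrome} and~\ref{LeGain} give an $[a,b,c]$ formula over $\Q$ with $a\le4R|G|$, $b=2^{m+1}$ and $c=ab/R$. Since $4R\le2^{2s+4}$, inequality (\ref{EqOrder}) shows that both $a$ and $b$ are at most $2^{2m^2+m+2s+4}$. Moreover,
$$2(s+1)^4-(2m^2+m+2s+4)=4s^3+5s^2+s-5>0,$$
and $2(s+1)^4\le\ell$. Hence $a,b\le n$, and (\ref{EqTile}) gives
$$S_{\Q}(n)\le 4n^2/R<4n^2\,2^{-(2s+1)} .$$
Finally, $s>(\ell/2)^{1/4}-2$, so $2s+1>(8\ell)^{1/4}-3$. This proves the bound.
\end{proof}

\subsection{Relation with the block design}
Take the elements of $G$ as points, and the cosets $K_yg$ with $y\in X$ and $g\in G$ as blocks. This is a $1$-design in which each point lies in $|X|$ blocks. A vector of $E_x$ is a function on the points that is constant on the blocks $K_xg$. By (\ref{EqCheck}) it sums to zero on every block $K_yg$ with $y\neq x$ and $[x,y]=0$.

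Thus $E_x$ lies in a code whose parity checks are the blocks of a $1$-design, as in \cite{wangzhang}. There the checks serve to repair erased symbols. Here they make $E_x$ orthogonal to $E_y$.

\section{Construction over the Complex Numbers}\label{sec4}
In this section $F$ is a field of characteristic other than $2$ in which $-1$ is a sum of two squares. This includes $\C$ and all fields of odd characteristic. Since
$$fg=\Big(\frac{f+g}2\Big)^2-\Big(\frac{f-g}2\Big)^2,$$
a product of two bilinear forms is a sum of three squares of bilinear forms. So it is enough to count products.

Fix $1\le k\le 2m$. Below, $S$ and $T$ range over the $k$-subsets of $\{1,\dots,2m\}$, and $U_S$ denotes $U_{x_S}$. Let $V$ be the space of vectors $v=(v_S)$ over $F$, and let $W=F^N$. Both carry the standard bilinear form. For a subset $I$ define the $W$-valued bilinear maps
\begin{align*}
f_I(v,w)&=\sum_{S\supseteq I}v_SU_Sw,\\
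g_I(v,w)&=\sum_{T}(-1)^{|I\cap T|}v_TU_Tw .
\end{align*}
The maps $f_I$ with $|I|=j$ form the syndrome of the word $(v_SU_Sw)_S$ under the inclusion matrix of $j$-subsets versus $k$-subsets. For $0\le j\le k$ define the quadrilinear form
\begin{equation}\label{EqFirst}
B_j(v,w,v',w')=\frac{(-1)^j}{2^k}\sum_{|I|=j}\langle f_I(v,w),g_I(v',w')\rangle .
\end{equation}

\begin{lemma}\label{LeLayers}
We have $\sum_{j=0}^kB_j=\langle v,v'\rangle\langle w,w'\rangle$. Moreover,
\begin{equation}\label{EqSecond}
B_j=\frac{(-1)^{k-j}}{2^k}\sum_{|L|=k-j}\langle f_L(v,w'),g_L(v',w)\rangle .
\end{equation}
\end{lemma}
\begin{proof}
Expand (\ref{EqFirst}) and sum over $j$. The term $v_Sv'_T\langle U_Sw,U_Tw'\rangle$ receives the coefficient
$$\frac1{2^k}\sum_{I\subseteq S}(-1)^{|I|+|I\cap T|}=\prod_{i\in S}\frac{1-(-1)^{|\{i\}\cap T|}}2 .$$
This is $1$ if $S=T$ and $0$ otherwise. Since $U_S$ is orthogonal, the first claim follows.

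By Lemma~\ref{LePauli} and (\ref{EqSubsets}),
$$\langle U_Sw,U_Tw'\rangle=(-1)^{k-|S\cap T|}\langle U_Sw',U_Tw\rangle .$$
Substitute this into the expansion of (\ref{EqFirst}), and replace the index $I\subseteq S$ by $L=S\setminus I$. As $|S\cap T|=|I\cap T|+|L\cap T|$, the result is (\ref{EqSecond}).
\end{proof}

Each $B_j$ can therefore be computed either from layer $j$ or from layer $k-j$. This choice survives when we tensor the construction with a copy in which $V$ and $W$ exchange roles.

\begin{lemma}\label{LeProduct}
For $n=N\binom{2m}{k}$ we have
$$S_F(n)\le3(k+1)^2N^2\binom{4m}{k}.$$
\end{lemma}
\begin{proof}
The spaces $V\otimes W$ and $W\otimes V$ both have dimension $n$. For $0\le i,j\le k$, define a quadrilinear form $C_{ij}(p,q,p',q')$ by its values on the pure tensors
\begin{align*}
p&=v_1\otimes w_2,& q&=w_1\otimes v_2,\\
p'&=v_1'\otimes w_2',& q'&=w_1'\otimes v_2',
\end{align*}
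namely
$$C_{ij}=B_i(v_1,w_1,v_1',w_1')\,B_j(v_2,w_2,v_2',w_2').$$
By Lemma~\ref{LeLayers}, $\sum_{i,j}C_{ij}=\langle p,p'\rangle\langle q,q'\rangle$.

Suppose $i+j\le k$. Apply (\ref{EqFirst}) to both factors and expand the inner products in coordinates. The product of a bilinear form in $(v_1,w_1)$ and one in $(v_2,w_2)$ extends to a bilinear form in $(p,q)$. The same holds for the primed variables. So $C_{ij}$ is a sum of $N^2\binom{2m}{i}\binom{2m}{j}$ products $\phi(p,q)\psi(p',q')$ of bilinear forms.

Suppose $i+j>k$. Apply (\ref{EqSecond}) to both factors. The product of a bilinear form in $(v_1,w_1')$ and one in $(v_2',w_2)$ extends to a bilinear form in $(p,q')$. The product of one in $(v_1',w_1)$ and one in $(v_2,w_2')$ extends to a bilinear form in $(p',q)$. So $C_{ij}$ is a sum of $N^2\binom{2m}{k-i}\binom{2m}{k-j}$ products $\phi(p,q')\psi(p',q)$.

In both cases the two lower indices add up to at most $k$. Since $k\le2m$, Vandermonde's identity bounds the number of products by $N^2\binom{4m}{k}$. Now set $p'=p$ and $q'=q$, sum over the $(k+1)^2$ pairs $(i,j)$, and write each product as three squares.
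\end{proof}

\begin{theorem}\label{ThComplex}
If $F=\C$, or if $F$ is a field of odd characteristic, then $S_F(n)=O(n^{1.587})$.
\end{theorem}
\begin{proof}
Take $m=5u$ and $k=2u$ in Lemma~\ref{LeProduct}, and let $n_u=2^{5u+1}\binom{10u}{2u}$. With $h$ the binary entropy function,
\begin{align*}
\log_2n_u&=10u\big(\tfrac12+h(\tfrac15)\big)+O(\log u),\\
\log_2S_F(n_u)&\le10u\big(1+2h(\tfrac1{10})\big)+O(\log u).
\end{align*}
We have $\frac12+h(\frac15)>1.2219$ and $1+2h(\frac1{10})<1.9380$, and $1.9380/1.2219<1.5861$. Thus $S_F(n_u)=O(n_u^{1.587})$. The ratios $n_{u+1}/n_u$ are bounded and $S_F$ is nondecreasing, so the bound holds for all $n$.
\end{proof}

\section{Comparisons with Other Constructions and Lower Bounds}

\subsection{Comparison with Other Constructions}
\subsubsection{The Hurwitz--Radon formulas}
Suppose that all the spaces $E_x$ of a packing are spanned by subsets of one orthogonal basis of $A$. The labels $x$ that share a basis vector satisfy $[x,y]=1$ in pairs. The rank of their binary Gram matrix shows that there are at most $2m+1$ of them, so the gain is at most $2m+1$. Such packings amount to sums of Hurwitz--Radon formulas.

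The packing of Section~\ref{sec3} has gain $2^{2\sqrt m-O(1)}$ instead. The price is that $\dim A$ is bounded only by $2^{O(m^2)}$, which accounts for the exponent $1/4$ in Theorem~\ref{ThReal}. The improvement over (\ref{EqHR}) therefore appears only for very large $n$.

\subsubsection{Hrube\v{s}'s construction}
The idea of combining products of anticommuting matrices with vectors that are orthogonal on commuting pairs is due to Hrube\v{s} \cite{hrubes}. So is the saving obtained by indexing with $k$-subsets and working in degree about $k/2$. His vectors need not lie in a positive definite space. Section~\ref{sec3} supplies a positive definite replacement by a different method.

The additions in Section~\ref{sec4} are the layer-by-layer identity of Lemma~\ref{LeLayers} and its use in a tensor product. Balancing an uneven construction against a permuted copy of itself is a standard device in fast matrix multiplication \cite{bcs}. It does not apply to (\ref{EqFormula}) directly, because a tensor product of two such formulas is in general not a formula. Lemma~\ref{LeLayers} removes this obstacle.

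\subsubsection{Packings from root systems}
Leung et al.\ \cite{leung} used the root system $\mathsf{E}_7$ and the symplectic graph on $\mathbb{F}_2^6$ to show that entanglement can increase zero-error capacity. Their configuration is the case $s=1$ of Section~\ref{sec3}. Lemma~\ref{LeGain} extends it, as a projective packing, to an infinite family whose gain is superpolynomial in $m$.

\subsection{Comparison with Lower Bounds}
A wide gap remains between the constructions and the known lower bounds.
\begin{itemize}
\item[(1)] Over $\R$ and $\C$, the lower bounds known to us are only linear in $n$; see \cite{shapiro,hwy2011}. Theorem~\ref{ThReal} rules out every real lower bound of the form $n^2/\log^C n$. Theorem~\ref{ThComplex} shows that the hypothesis $S_{\C}(n)=\Omega(n^{1+\epsilon})$ of \cite{hwy2011} can hold only with $\epsilon\le0.587$.
\item[(2)] Over the integers it is known that $S_{\Z}(n)=\Omega(n^{6/5})$ \cite{hwy2013}. Our formulas have denominators, so they do not improve (\ref{EqHR}) over $\Z$.
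\end{itemize}

\section{Conclusions}
We have turned parity check matrices of small rank into sum-of-squares formulas. A matrix built from a cuspidal character shows that the Hurwitz--Radon bound is not optimal over $\Q$ or $\R$, by more than any power of $\log n$. Inclusion matrices of subsets lower the exponent over $\C$ to $1.587$. It remains open whether $S_{\R}(n)=O(n^{2-\epsilon})$ for some $\epsilon>0$, and whether $S_{\Z}(n)=o(n^2/\log n)$.

\begin{thebibliography}{99}

\bibitem{bcs}
P.~B\"urgisser, M.~Clausen, and M.~A. Shokrollahi,
\newblock {\it Algebraic Complexity Theory},
\newblock Springer, Berlin, 1997.

\bibitem{carter}
R.~W. Carter,
\newblock {\it Finite Groups of Lie Type: Conjugacy Classes and Complex Characters},
\newblock Wiley, New York, 1985.

\bibitem{hrubes}
P.~Hrube\v{s},
\newblock ``A subquadratic upper bound on sum-of-squares composition formulas,''
\newblock in {\it Proc. 39th Computational Complexity Conference (CCC)}, 2024.

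\bibitem{hwy2011}
P.~Hrube\v{s}, A.~Wigderson, and A.~Yehudayoff,
\newblock ``Non-commutative circuits and the sum-of-squares problem,''
\newblock {\it J. Amer. Math. Soc.}, vol.~24, pp.~871--898, 2011.

\bibitem{hwy2013}
P.~Hrube\v{s}, A.~Wigderson, and A.~Yehudayoff,
\newblock ``An asymptotic bound on the composition number of integer sums of squares formulas,''
\newblock {\it Canad. Math. Bull.}, vol.~56, pp.~70--79, 2013.

\bibitem{hurwitz1898}
A.~Hurwitz,
\newblock ``\"Uber die Composition der quadratischen Formen von beliebig vielen Variabeln,''
\newblock {\it Nachr. Ges. Wiss. G\"ottingen}, pp.~309--316, 1898.

\bibitem{hurwitz1923}
A.~Hurwitz,
\newblock ``\"Uber die Komposition der quadratischen Formen,''
\newblock {\it Math. Ann.}, vol.~88, pp.~1--25, 1923.

\bibitem{leung}
D.~Leung, L.~Man\v{c}inska, W.~Matthews, M.~Ozols, and A.~Roy,
\newblock ``Entanglement can increase asymptotic rates of zero-error classical communication over classical channels,''
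\newblock {\it Comm. Math. Phys.}, vol.~311, pp.~97--111, 2012.

\bibitem{lusztig1977}
G.~Lusztig,
\newblock ``Irreducible representations of finite classical groups,''
\newblock {\it Invent. Math.}, vol.~43, pp.~125--175, 1977.

\bibitem{lusztig1978}
G.~Lusztig,
\newblock {\it Representations of Finite Chevalley Groups},
\newblock CBMS Regional Conf. Ser. in Math., no.~39, Amer. Math. Soc., Providence, 1978.

\bibitem{radon}
J.~Radon,
\newblock ``Lineare Scharen orthogonaler Matrizen,''
\newblock {\it Abh. Math. Sem. Univ. Hamburg}, vol.~1, pp.~1--14, 1922.

\bibitem{roberson}
D.~E. Roberson,
\newblock {\it Variations on a Theme: Graph Homomorphisms},
\newblock Ph.D. thesis, University of Waterloo, 2013.

\bibitem{shapiro}
D.~B. Shapiro,
\newblock {\it Compositions of Quadratic Forms},
\newblock de Gruyter, Berlin, 2000.

\bibitem{wangzhang}
A.~Wang and Z.~Zhang,
\newblock ``Achieving arbitrary locality and availability in binary codes,''
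\newblock {\it arXiv preprint arXiv:1501.04264}, 2015.

\end{thebibliography}
\end{document}
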